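\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\mc}{\mathbb{C}}
\newcommand{\mr}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\db}{\bar\partial}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Uniform estimates for $\db$ and bounded pluricanonical forms]{Uniform estimates for the $\db$-equation on complete K\"ahler manifolds and bounded pluricanonical forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L$ be a Hermitian holomorphic line bundle on a complete K\"ahler manifold $(M,\omega)$, whose curvature $\Theta$ is bounded above and satisfies H\"ormander's condition $\Theta+\Ric\geq\eps\omega$.
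We prove that the $\db$-equation with values in $L$ can be solved with $L^p$ estimates for all $2\leq p\leq\infty$, in every degree and for every $\eps>0$.
No bound on the injectivity radius or the sectional curvature is needed.
This gives uniform estimates for pluricanonical forms on all bounded pseudoconvex domains, with constants depending only on the dimension, and the Kodaira vanishing theorem for bounded forms on all coverings of projective manifolds.
We also obtain division and interpolation theorems for bounded sections.
The estimate fails for each $p<2$, and in general it cannot be achieved by a linear operator.
The proof rests on the comparison principle for the complex Monge--Amp\`ere operator.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By the theorem of Andreotti--Vesentini \cite{AV65} and H\"ormander \cite{Ho65}, positivity of curvature suffices to solve the $\db$-equation with $L^2$ estimates on a complete K\"ahler manifold.
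In higher dimensions, the known estimates in the supremum norm require either a special geometry or stronger positivity.
In this paper we show that neither is needed when the curvature is bounded above.

We first fix some notation.
Let $(M,\omega)$ be a connected complete K\"ahler manifold of dimension $n$, with volume form $dV=\omega^n/n!$ and Ricci form $\Ric$.
Let $L$ be a holomorphic line bundle on $M$ with a smooth Hermitian metric, locally $e^{-\varphi}$, and curvature $\Theta=\ddb\varphi$.
For an $L$-valued form $f$, we denote by $\|f\|_p$ the norm of $|f|$ in $L^p(M,dV)$.
The operator $\db$ is taken in the sense of distributions.

\begin{thm}\label{thm:main}
Suppose that, for some $0<\eps\leq1$,
\begin{equation}\label{eq:curv}
\Theta+\Ric\geq\eps\omega\qquad\text{and}\qquad\Theta\leq\omega.
\end{equation}
Let $q\geq1$, and let $f$ be a $\db$-closed $L$-valued $(0,q)$-form which lies in $L^{p_0}$ for some $p_0\in[2,\infty]$.
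Then there is a solution of $\db u=f$ such that
\[
\|u\|_p\leq C_n\,\eps^{-(n+1)/2}\,\|f\|_p\qquad\text{for all }p\in[2,\infty],
\]
where $C_n$ depends only on $n$.
\end{thm}

The first condition in \eqref{eq:curv} is the one in the $L^2$ theorem.
Any upper bound $\Theta\leq\Lambda\omega$ is reduced to the second by rescaling $\omega$.
Note that a single solution serves for all exponents.

Our starting point is the work of Deng--Wang--Zhang--Zhou \cite{DWZZ20}, who showed that spaces of $L^p$ holomorphic functions and pluricanonical forms are strong invariants of complex manifolds.
Their results are most complete for $p<2$.
In that range the factor $|F|^{p-2}$, with $F$ holomorphic, comes from a plurisubharmonic weight, so the $L^2$ theory applies through the iteration of Berndtsson--P\u aun \cite{BP10}.
For $p>2$ this weight has the wrong sign.
Theorem \ref{thm:main} supplies an existence theory for pluricanonical forms in that range.

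\begin{thm}\label{thm:KE}
Let $(M,\omega)$ be a complete K\"ahler manifold with $\Ric=-\omega$, and let $L=mK_M$, $m\geq2$, carry the induced metric.
Then the conclusion of Theorem \ref{thm:main} holds with a constant depending only on $n$.
If $M$ is a domain in $\mc^n$, it holds for every real $m>1$, with a constant depending only on $n$ and $m$.
\end{thm}

Every bounded pseudoconvex domain $\Omega\subset\mc^n$ has such a metric, by Cheng--Yau \cite{CY80} and Mok--Yau \cite{MY83}.
Write $dV=\kappa\,d\lambda$, where $d\lambda$ is Lebesgue measure.
Then $mK_\Omega$ is the trivial bundle with weight $m\log\kappa$, and the norms are
\[
\|f\|_{p,m}:=\big\||f|_\omega\,\kappa^{-m/2}\big\|_{L^p(\Omega,\kappa d\lambda)}.
\]
For functions, $p=2/m$ gives the pseudonorm studied in \cite{DWZZ20}, and $p=\infty$ gives the analogue of the Bers norm.
Thus, with no regularity of $\partial\Omega$, we can solve $\db u=f$ with
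\[
\sup_\Omega|u|_\omega\,\kappa^{-m/2}\leq C_{n,m}\sup_\Omega|f|_\omega\,\kappa^{-m/2},\qquad m>1.
\]
The unweighted spaces with $p>2$ correspond to $m=2/p<1$ and are not covered.
For them the estimate is false, as shown by Forn\ae ss--Sibony \cite{FS93}.

Next we state the consequence for coverings.
Here the norms are defined by metrics pulled back from the base.

\begin{thm}\label{thm:cover}
Let $A$ be an ample line bundle on a projective manifold $X$, let $\pi:M\to X$ be any connected unramified covering, and let $L=\pi^*(K_X\otimes A)$.
\begin{itemize}
\item[(1)] The conclusion of Theorem \ref{thm:main} holds with a constant independent of $\pi$.
In particular, the $L^p$ Dolbeault cohomology of $L$ vanishes in all degrees $q\geq1$, for $2\leq p\leq\infty$.
\item[(2)] Let $Y\subset X$ be a smooth hypersurface with $A\otimes\mathcal O(-Y)$ ample, and let $2\leq p\leq\infty$.
Then every $L^p$ holomorphic section of $L$ on $\pi^{-1}(Y)$ extends to an $L^p$ holomorphic section on $M$.
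\end{itemize}
\end{thm}

The method applies to other $L^2$ existence theorems.
We give the resulting form of Skoda's division theorem \cite{Sk72}.
For $p=\infty$ it contains a corona theorem for bounded pluricanonical forms.

\begin{thm}\label{thm:division}
Let $\Omega\subset\mc^n$ be a bounded pseudoconvex domain, and let $g=(g_1,\dots,g_N)\not\equiv0$ be holomorphic on $\Omega$ with $|g|\leq1$.
Let $k=\min(n,N-1)$, $\alpha>1$, $m>1$ and $2\leq p\leq\infty$.
Then every holomorphic function $f$ for which the right side below is finite can be written as $f=\sum g_ju_j$, with $u=(u_1,\dots,u_N)$ holomorphic and
\[
\|u\|_{p,m}\leq C_{n,m,\alpha}\,\big\|f\,|g|^{-\alpha k-1}\big\|_{p,m}.
\]
\end{thm}

The simultaneous estimate also yields an analogue of the interpolation theorem of Jones for Hardy spaces \cite{Jo83}.
Let $A^p(M,L)$ be the space of $L^p$ holomorphic sections of $L$.

\begin{thm}\label{thm:interp}
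Assume \eqref{eq:curv}.
If a holomorphic section of $L$ equals $s_2+s_\infty$ with $s_p\in L^p$, then it equals $s_2'+s_\infty'$ with $s_p'\in A^p(M,L)$ and $\|s_p'\|_p\leq C_{n,\eps}\|s_p\|_p$, for $p=2,\infty$.
Hence $(A^2,A^\infty)_{1-2/p,\,p}=A^p$ for $2<p<\infty$.
\end{thm}

Our last result shows that Theorem \ref{thm:main} cannot be improved in three natural directions.

\begin{thm}\label{thm:sharp}
\begin{itemize}
\item[(1)] Theorem \ref{thm:main} is false without the condition $\Theta\leq\omega$, already for $M=\mc$ and $p=\infty$.
\item[(2)] Let $1\leq p<2$ and $n>p/(2-p)$.
On the unit ball in $\mc^n$ there are $\omega$ and $L$ satisfying \eqref{eq:curv}, and a $\db$-closed $(0,1)$-form in $L^p$, for which there is no solution in $L^p$.
\item[(3)] Let $n\geq2$.
There are $X$ and $A$ as in Theorem \ref{thm:cover}, with $\dim X=n$, and finite coverings $X_j\to X$ with the following property.
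If $T_j$ is any linear right inverse of $\db$ on the bounded $\db$-closed $L$-valued $(0,1)$-forms on $X_j$, then $\|T_j\|_{L^\infty\to L^\infty}\to\infty$.
\end{itemize}
\end{thm}

In dimension one, weighted uniform estimates were studied by Christ \cite{Ch91} and Berndtsson \cite{Be92}, and counterexamples for general subharmonic weights were found by Forn\ae ss--Sibony \cite{FS91}.
In higher dimensions, pointwise and uniform estimates on $\mc^n$, the ball and other special domains are due to Berndtsson \cite{Be97}, Delin \cite{De98}, Schuster--Varolin \cite{SV14} and Dong--Li--Treuer \cite{DLT23}.
On complete K\"ahler manifolds, X.-D.~Li \cite{Li10} obtained $L^p$ estimates under positivity conditions on the Weitzenb\"ock curvature.
The closest earlier results concern manifolds of bounded geometry, where the kernels attached to $L^k$ decay like $e^{-c\sqrt k\,d(x,y)}$; see Ma--Marinescu \cite{MM15}, and also Gromov \cite{Gr99}.
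This gives $L^p$ bounds when $k$ is so large that the decay beats the volume growth.
By Theorem \ref{thm:sharp} (3), no estimate of a solution kernel can prove Theorem \ref{thm:main}, and the $L^2$-minimal solution does not satisfy it.
The situation resembles the one found by Bourgain--Brezis \cite{BB03} for the divergence equation.

The proof of Theorem \ref{thm:main} has three steps.
First, for a given function $\mu\geq0$ we construct a weight $\psi$ with $\ddb\psi\geq-\frac\eps2\omega$ and $e^{-\psi}\geq\mu$, such that $e^{-\psi}$ is comparable to $\mu$ in every $L^r$ norm.
This is the new point.
We take $\psi$ to be a plurisubharmonic envelope.
Its Monge--Amp\`ere measure is carried by the contact set and has bounded density, so the comparison principle bounds the volumes of its sublevel sets.
Second, the $L^2$ theorem gives a solution for each such weight, and the Hahn--Banach theorem then gives one solution with good averages on all unit balls.
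Passing from weighted $L^2$ estimates to other norms is the idea of Rubio de Francia's extrapolation \cite{RdF84}, and a similar minimax argument was used for the corona problem by Amar \cite{Am03}.
Third, the heat semigroup turns the averages into pointwise bounds.

\section{Plurisubharmonic weights with controlled distribution}\label{sec:weights}

In this section $(M,\omega)$ is a complete K\"ahler manifold with $\Ric\geq-\omega$.
This inequality follows from \eqref{eq:curv}.
The letter $C$ denotes constants depending only on $n$, unless stated otherwise.

\subsection{A geometric preparation}\label{subsec:prep}
Let $\Delta=\tr_\omega\ddb$, which is half of the Laplace--Beltrami operator, and let $P_t=e^{t\Delta}$.
The operators $P_t$ have smooth positive symmetric kernels $p_t(x,y)$ and are contractions on every $L^r$, $1\leq r\leq\infty$.

Fix a maximal set $\mathcal N\subset M$ of points at mutual distance at least $1$.
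Fix a Borel partition $\{Q_a\}_{a\in\mathcal N}$ of $M$ with $B(a,\frac12)\subset Q_a\subset B(a,1)$, and put $v_a=\vol Q_a$.
A \emph{step function} is a function which is constant on each $Q_a$.
For $G\geq0$, let $\E G$ be the step function with values $v_a^{-1}\int_{Q_a}G\,dV$.
We use four standard consequences of the Ricci bound.

\begin{itemize}
\item[(G1)] By the Bishop--Gromov inequality there is $\gamma=\gamma(n)>0$ such that
\[
\vol B(a,R)\leq Ce^{\gamma R}v_a,\quad\sum_{b\in\mathcal N}e^{-\gamma d(a,b)}\leq C,\quad\sum_{b\in\mathcal N}e^{-\gamma d(a,b)}v_b\leq Cv_a.
\]
In particular the balls $B(a,4)$ have bounded overlap, and cells at bounded distance have comparable volumes.

\item[(G2)] By \cite[Theorem 6.33]{CC96} there are smooth functions $0\leq\phi_a\leq1$, equal to $1$ on $B(a,1)$ and supported in $B(a,2)$, with $|d\phi_a|+|\Delta\phi_a|\leq C$.
The partition of unity $\zeta_a=\phi_a/\sum_b\phi_b$ satisfies the same estimate.

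\item[(G3)] The Harnack inequality of Li--Yau \cite{LY86} gives $p_t(x,y)\leq Cp_3(x,y')$ for $1\leq t\leq2$ and $d(y,y')\leq2$.
Hence
\[
P_tG\leq C\,P_3(\E G),\qquad G\geq0,\quad1\leq t\leq2.
\]

\item[(G4)] If $G\geq0$ is smooth and $\Delta G\geq-nG$, then
\[
\sup_{B(a,2)}G\leq Cv_a^{-1}\int_{B(a,4)}G\,dV.
\]
This is the mean value inequality of Li--Schoen \cite{LS84} for the subharmonic function $G(x)\cosh(\sqrt{2n}\,y)$ on $M\times\mr$.
\end{itemize}

\subsection{A comparison principle on complete manifolds}
Fix $0<\delta\leq1$ and put $\theta=\delta\omega$.
A function $\psi$ is \emph{$\theta$-psh} if its sum with each local potential of $\theta$ is plurisubharmonic.
We write $\theta_\psi=\theta+\ddb\psi$.
For locally bounded $\psi$ we use the calculus of Bedford--Taylor \cite{BT82}; see also \cite[Chapter 3]{GZ17}.

For compact $M$ the next lemma follows from the usual comparison principle.
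In general the sublevel sets of $\psi$ need not be relatively compact, and the boundary terms have to be controlled.

\begin{lem}\label{lem:comparison}
Let $\psi$ be a bounded $\theta$-psh function and let $\tau\in\mr$.
Suppose that $\{\psi<\tau\}$ has finite measure with respect to $\theta_\psi^n$.
Then
\[
\int_M(t-\psi)_+\,\theta^n\leq\int_M(t-\psi)_+\,\theta_\psi^n\qquad\text{for all }t<\tau.
\]
\end{lem}

\begin{proof}
Put $\nu_j=\theta_\psi^j\wedge\theta^{n-j}$ and $S_j=\theta_\psi^j\wedge\theta^{n-1-j}$, so that $\nu_{j+1}-\nu_j=\ddb\psi\wedge S_j$.
For real $G\in C^1(\mr)$ and real $\chi\in C_c^\infty(M)$, integration by parts gives
\begin{equation}\label{eq:parts}
\begin{split}
\int\chi^2G(\psi)(\nu_{j+1}-\nu_j)={}&-\int\chi^2G'(\psi)\,i\partial\psi\wedge\db\psi\wedge S_j\\
&-2\operatorname{Re}\int\chi G(\psi)\,i\partial\chi\wedge\db\psi\wedge S_j.
\end{split}
\end{equation}
This identity is linear in the test function $\chi^2$, so it follows from the smooth case by local regularization and the Bedford--Taylor convergence theorems.

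Let $B_R$ be the ball of radius $R$ about a fixed point.
Take $0\leq\chi\leq1$ equal to $1$ on $B_R$, supported in $B_{R+1}$, with $|\partial\chi|\leq2$.
Then
\[
i\partial\chi\wedge\db\chi\wedge S_j\leq4\delta^{-1}\,\mathbf 1_{B_{R+1}\setminus B_R}\,\nu_j.
\]
Below, $c$ denotes constants which may depend on $M,\psi,\delta,t$, but not on $R$ or $N$.

First take $G(x)=e^x$.
By the Cauchy--Schwarz inequality, the right side of \eqref{eq:parts} is at most $\int e^\psi\,i\partial\chi\wedge\db\chi\wedge S_j$.
Since $\psi$ is bounded, we get $\nu_{j+1}(B_R)\leq c\,\nu_j(B_{R+1})$.
By (G1) and induction,
\begin{equation}\label{eq:growth}
\nu_j(B_R)\leq ce^{\gamma R},\qquad0\leq j\leq n.
\end{equation}

Next fix $t<\tau$ and a real number $N>1$.
Put $w=(t-\psi)_+$ and take $G(x)=-(t-x)_+^N$.
The right side of \eqref{eq:parts} is now at most $N^{-1}\int w^{N+1}\,i\partial\chi\wedge\db\chi\wedge S_j$.
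With $I(R)=\int_{B_R}w^N\nu_j$ and $J=\int_Mw^N\nu_{j+1}$, we obtain
\begin{equation}\label{eq:iterate}
I(R)\leq J+\frac cN\big(I(R+1)-I(R)\big).
\end{equation}

We claim that $\nu_j(\{\psi<t\})<\infty$ for all $j$ and all $t<\tau$.
This holds for $j=n$.
Assume it for $j+1$, so that $J<\infty$.
Choose $N$ with $c/N\leq e^{-\gamma}/2$.
Iterating \eqref{eq:iterate} gives
\[
I(R)\leq2J+(e^{-\gamma}/2)^kI(R+k),
\]
and the last term tends to $0$ as $k\to\infty$, by \eqref{eq:growth}.
So $\int_Mw^N\nu_j<\infty$, and $\nu_j(\{\psi<t'\})<\infty$ for $t'<t$.
As $t<\tau$ is arbitrary, the claim follows.

By the claim, $I(R)$ is bounded in $R$ for every $N>1$.
Letting $R\to\infty$ in \eqref{eq:iterate}, and then $N\to1$, we get $\int w\,\nu_j\leq\int w\,\nu_{j+1}$ for $0\leq j<n$.
These inequalities together prove the lemma.
\end{proof}

\subsection{Construction of the weights}
The next lemma says that an envelope is not much smaller than its obstacle, in the sense of distribution functions.
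The description of its Monge--Amp\`ere measure used in the proof is well known; compare Berman \cite{Bm09}.

\begin{lem}\label{lem:envelope}
Let $g\in C^\infty(M)$ be bounded below, with sublevel sets of finite volume and with $\Delta g\leq C$.
Then there is a locally bounded $\theta$-psh function $\psi\leq g$ such that
\[
\int_M(t-\psi)_+\,dV\leq C\delta^{-n}\int_M(t-g)_+\,dV\qquad\text{for all }t\in\mr.
\]
\end{lem}

\begin{proof}
For $\tau\leq+\infty$, let $\psi_\tau$ be the supremum of all $\theta$-psh functions which are at most $\min(g,\tau)$.
The obstacle is continuous and bounded below, so $\psi_\tau$ is $\theta$-psh and bounded below.
We take $\psi=\psi_\infty$.
Since $\psi\geq\psi_\tau$, it is enough to prove the inequality for the bounded function $\psi_\tau$, with $t<\tau<\infty$.

By balayage \cite[\S9]{BT82}, the measure $\theta_{\psi_\tau}^n$ vanishes on the open set $\{\psi_\tau<\min(g,\tau)\}$.
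Its restriction to $\{\psi_\tau<\tau\}$ is therefore carried by $Z=\{\psi_\tau=g<\tau\}$.

Let $x\in Z$.
As $g$ touches $\psi_\tau$ from above at $x$, we have $\theta+\ddb g\geq0$ at $x$.
Let $\rho$ be a local potential of $\theta+\omega$.
Near $x$ the functions $U=\rho+\psi_\tau$ and $W=\rho+g$ are plurisubharmonic, and $U\leq W$.
Demailly's inequality
\[
(\ddb\max(U,W))^n\geq\mathbf 1_{\{U\geq W\}}(\ddb U)^n
\]
(see \cite[Chapter 3]{GZ17}) gives, near $x$,
\[
\mathbf 1_Z\,\theta_{\psi_\tau}^n\leq\mathbf 1_Z\,(\ddb U)^n\leq(\theta+\omega+\ddb g)^n\leq C\,dV.
\]
The last step holds because the form $\theta+\omega+\ddb g$ is positive there and has bounded trace.

Thus $\theta_{\psi_\tau}^n\leq C\mathbf 1_Z\,dV$ on $\{\psi_\tau<\tau\}$, and $Z$ has finite volume.
Lemma \ref{lem:comparison} now gives
\[
n!\,\delta^n\int_M(t-\psi_\tau)_+\,dV\leq C\int_Z(t-g)_+\,dV.\qedhere
\]
\end{proof}

For $F\geq0$ on $M$, let $F^*$ be its decreasing rearrangement on $(0,\infty)$.
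We recall from \cite{BS88} that
\begin{equation}\label{eq:K}
\int_0^rF^*=\inf_{s>0}\Big(rs+\int_M(F-s)_+\,dV\Big).
\end{equation}

\begin{prop}\label{prop:weights}
Let $\mu\geq0$ be a nonzero step function which vanishes outside finitely many cells.
There is a locally bounded $\theta$-psh function $\psi$ such that $e^{-\psi}\geq\mu$ and
\[
\int_MFe^{-\psi}dV\leq C\delta^{-n}\int_0^\infty F^*\mu^*\qquad\text{for every measurable }F\geq0.
\]
\end{prop}

\begin{proof}
Let $\mu_a$ be the value of $\mu$ on $Q_a$, and set
\[
c_b=\sum_ae^{-\gamma d(a,b)}\mu_a,\qquad h=\sum_bc_b\phi_b.
\]
Then $h$ is smooth and positive, and $h\geq c_a\geq\mu_a$ on $Q_a$.
Only indices with $d(a,b)\leq3$ contribute to $h$ on $Q_a$, and for these $c_b\leq Cc_a$.
By (G2), $|dh|+|\Delta h|\leq Ch$.
So $g=-\log h$ satisfies $\Delta g\leq C$.

By (G1), the positive linear map $\mu\mapsto h$ has norm at most $C_1=C_1(n)$ in both $L^1$ and $L^\infty$.
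In particular $g$ satisfies the assumptions of Lemma \ref{lem:envelope}.
Writing $\mu=\min(\mu,s/C_1)+(\mu-s/C_1)_+$, we also find
\[
\int_M(h-s)_+\,dV\leq\int_M(C_1\mu-s)_+\,dV,\qquad s>0.
\]

Let $\psi$ be given by Lemma \ref{lem:envelope}, so that $e^{-\psi}\geq h\geq\mu$.
For $s=e^{-t_0}$ we have the identity
\[
(e^{-x}-s)_+=s\,(t_0-x)_++\int_{-\infty}^{t_0}e^{-t}(t-x)_+\,dt.
\]
Hence
\[
\int_M(e^{-\psi}-s)_+\,dV\leq C\delta^{-n}\int_M(h-s)_+\,dV\leq C\delta^{-n}\int_M(C_1\mu-s)_+\,dV.
\]
By \eqref{eq:K}, $\int_0^r(e^{-\psi})^*\leq C\delta^{-n}\int_0^r\mu^*$ for all $r>0$.
The decreasing function $F^*$ is a superposition of functions $\mathbf 1_{(0,r)}$.
So the Hardy--Littlewood inequality gives
\[
\int_MFe^{-\psi}dV\leq\int_0^\infty F^*(e^{-\psi})^*\leq C\delta^{-n}\int_0^\infty F^*\mu^*.\qedhere
\]
\end{proof}

\section{From $L^2$ estimates to uniform estimates}

We prove Theorem \ref{thm:main} in this section, by carrying out the second and third steps described in the introduction.

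\subsection{An extrapolation theorem}
The following statement does not refer to any particular equation.

\begin{thm}\label{thm:extrapolation}
Let $(M,\omega)$ be a complete K\"ahler manifold with $\Ric\geq-\omega$, and let $0<\delta\leq1$.
Let $\mathcal S$ be a closed convex set of $L^2_{\rm loc}$ sections of a Hermitian vector bundle on $M$.
Let $F\geq0$ lie in $L^{r_0}$ for some $r_0\in[1,\infty]$.
Suppose that for every locally bounded $\delta\omega$-psh function $\psi$ with $\int Fe^{-\psi}dV<\infty$ there is $u\in\mathcal S$ with
\[
\int_M|u|^2e^{-\psi}dV\leq\int_MFe^{-\psi}dV.
\]
Then there is $u\in\mathcal S$ such that $\|\E|u|^2\|_r\leq C\delta^{-n}\|F\|_r$ for all $r\in[1,\infty]$.
\end{thm}

\begin{proof}
Let $D=C\delta^{-n}$ be the constant in Proposition \ref{prop:weights}.
Identify the real step functions with $\mr^{\mathcal N}$, with the product topology, and put
\begin{align*}
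\mathcal K&=\{G:\ \|G\|_r\leq D\|F\|_r\text{ for all }r\in[1,\infty]\},\\
\mathcal C&=\{G:\ G\geq\E|u|^2\text{ for some }u\in\mathcal S\}.
\end{align*}
We have to show that these two convex sets meet.

The set $\mathcal K$ is closed by Fatou's lemma.
Each coordinate is bounded on it, so it is compact.
The set $\mathcal C$ is nonempty by Proposition \ref{prop:weights} and the hypothesis.
It is also closed.
Indeed, if $\E|u_k|^2\leq G_k\to G$ with $u_k\in\mathcal S$, then a subsequence of $u_k$ converges weakly in $L^2_{\rm loc}$.
Its limit $u$ lies in $\mathcal S$ and satisfies $\E|u|^2\leq G$.

Suppose that $\mathcal K\cap\mathcal C=\emptyset$.
By the Hahn--Banach theorem there is a step function $\mu\neq0$, vanishing outside finitely many cells, such that
\begin{equation}\label{eq:separate}
\sup_{G\in\mathcal K}\int_MG\mu\,dV<\inf_{G\in\mathcal C}\int_MG\mu\,dV.
\end{equation}
We have $\mu\geq0$, because $\mathcal C$ is stable under adding nonnegative step functions.
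Take $\psi$ from Proposition \ref{prop:weights}, and then $u$ from the hypothesis.
Then
\[
\int_M(\E|u|^2)\,\mu\,dV=\int_M|u|^2\mu\,dV\leq\int_MFe^{-\psi}dV\leq D\int_0^\infty F^*\mu^*.
\]

On the other hand, list the cells on which $\mu>0$ in decreasing order of the values of $\mu$.
Let $I_1,I_2,\dots$ be consecutive intervals, starting at $0$, whose lengths are the volumes of these cells.
Define $G$ to be $D|I_j|^{-1}\int_{I_j}F^*$ on the $j$-th cell and $0$ elsewhere.
Then $G\in\mathcal K$ by Jensen's inequality, and $\int G\mu\,dV=D\int_0^\infty F^*\mu^*$.
This contradicts \eqref{eq:separate}.
\end{proof}

\subsection{Smoothing by the heat semigroup}
Let $\square=\db\db^*+\db^*\db$ act on $L$-valued $(0,q)$-forms, $0\leq q\leq n$.
Since $M$ is complete, $\square$ is essentially self-adjoint, and $e^{-t\square}$ commutes with $\db$ on the domain of $\db$ in $L^2$.
The following estimate is of a type introduced by Bakry \cite{Ba87}.

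\begin{lem}\label{lem:heat}
Assume \eqref{eq:curv}.
For every $L$-valued $(0,q)$-form $w\in L^2$ and $0<t\leq1$,
\[
|e^{-t\square}w|^2+t\,|\db^*e^{-t\square}w|^2\leq C\,P_t|w|^2.
\]
\end{lem}

\begin{proof}
For a real $(1,1)$-form $\beta$, let $\beta^{[q]}$ be the induced Hermitian endomorphism of $(0,q)$-forms.
Its eigenvalues are the sums of $q$ eigenvalues of $\beta$.
The Bochner--Kodaira formula reads $2\square=\nabla^*\nabla+\mathcal R$, where
\[
\mathcal R=(\Theta+\Ric)^{[q]}+\big(\Theta^{[q]}-\tr_\omega\Theta\big).
\]
By \eqref{eq:curv}, $\mathcal R\geq-n$ in every degree.
So $w_t=e^{-t\square}w$ satisfies
\[
(\partial_t-\Delta)|w_t|^2\leq-|\nabla w_t|^2+n|w_t|^2,
\]
and the same inequality holds for $\db^*w_t$.
Since $|\db^*w_t|^2\leq n|\nabla w_t|^2$, the function
\[
Z_t=e^{-nt}\Big(|w_t|^2+\frac tn|\db^*w_t|^2\Big)
\]
satisfies $(\partial_t-\Delta)Z\leq0$.
By the spectral theorem, $Z_t$ is bounded in $L^1$ and tends to $|w|^2$ in $L^1$ as $t\to0$.

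Thus $Y_t=(Z_t-P_t|w|^2)_+$ is a weak subsolution of the heat equation, is bounded in $L^1$, and tends to $0$ in $L^1$.
Let $\chi$ be a finite sum of the functions $\zeta_a$.
Then
\[
\int_M\chi Y_t\,dV\leq\int_0^t\!\!\int_M|\Delta\chi|\,Y_s\,dV\,ds.
\]
As the sum exhausts $\mathcal N$, the functions $\Delta\chi$ stay bounded and tend to $0$ pointwise.
Hence $Y_t=0$, that is, $Z_t\leq P_t|w|^2$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
We need the $L^2$ theorem with nonsmooth weights.
The form below is obtained from Demailly's theorem by viewing $L$-valued $(0,q)$-forms as $(n,q)$-forms with values in $L\otimes K_M^{-1}$.

\begin{lem}[{\cite[Th\'eor\`eme 5.1]{Dem82}}]\label{lem:L2}
Let $(M,\omega)$ be a complete K\"ahler manifold.
Let $\psi$ be quasi-plurisubharmonic, with $\Theta+\Ric+\ddb\psi\geq\eta\omega$ for some $\eta>0$.
Let $f$ be a $\db$-closed $L$-valued $(0,q)$-form, $q\geq1$, with $\int|f|^2e^{-\psi}dV<\infty$.
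Then $\db u=f$ has a solution with
\[
\int_M|u|^2e^{-\psi}dV\leq\eta^{-1}\int_M|f|^2e^{-\psi}dV.
\]
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\mathcal S$ be the set of all $L^2_{\rm loc}$ solutions of $\db v=f$.
By Lemma \ref{lem:L2}, Theorem \ref{thm:extrapolation} applies with $\delta=\eps/2$ and $F=2\eps^{-1}|f|^2$.
We obtain $v$ with $\db v=f$ and
\begin{equation}\label{eq:averaged}
\|\E|v|^2\|_{p/2}\leq C\eps^{-n-1}\|f\|_p^2,\qquad2\leq p\leq\infty.
\end{equation}

Choose $\chi_k\in C_c^\infty(M)$ with $0\leq\chi_k\leq1$, $\chi_k=1$ on $B_k$ and $|d\chi_k|\leq1/k$.
Put $f_k=\db(\chi_kv)=\chi_kf+\db\chi_k\wedge v$, and
\[
u_k=e^{-\square}(\chi_kv)+\int_0^1\db^*e^{-t\square}f_k\,dt.
\]
The integral converges in $L^2$.
Since $\db f_k=0$, we have
\[
\db u_k=e^{-\square}f_k+(f_k-e^{-\square}f_k)=f_k.
\]
By Lemma \ref{lem:heat}, (G3) and the Cauchy--Schwarz inequality, $|u_k|^2\leq H+k^{-2}H'$, where
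\[
H=C\,P_3(\E|v|^2)+C\int_0^1P_t|f|^2\,\frac{dt}{\sqrt t},\qquad H'=C\int_0^1P_t|v|^2\,\frac{dt}{\sqrt t}.
\]
As the $P_t$ are contractions, \eqref{eq:averaged} gives $\|H\|_{p/2}\leq C\eps^{-n-1}\|f\|_p^2$ for all $p\in[2,\infty]$.
In particular $H\in L^1_{\rm loc}$.
By (G3) we also have $P_1H'\leq CP_3(\E|v|^2)$, which is finite almost everywhere.
Since the heat kernel is positive and continuous, $H'\in L^1_{\rm loc}$.

So a subsequence of $u_k$ converges weakly in $L^2_{\rm loc}$ to a form $u$ with $\db u=f$.
For each $k$ the condition $|u|^2\leq H+k^{-2}H'$ defines a closed convex set, which contains $u_l$ for all $l\geq k$.
Hence $|u|^2\leq H$, and the theorem follows.
\end{proof}

\section{Applications to pluricanonical forms and coverings}

We now deduce Theorems \ref{thm:KE}--\ref{thm:interp}.

\subsection{Vanishing and extension}

\begin{proof}[Proof of Theorem \ref{thm:KE}]
We have $\Theta=m\omega$ and $\Ric=-\omega$.
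So \eqref{eq:curv} holds for the metric $m\omega$, with $\eps=1-1/m$.
Returning to the metric $\omega$, we get the constant $C_nm^{-1/2}(1-1/m)^{-(n+1)/2}$.
It is bounded for $m\geq2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cover}]
(1) Give $A$ a metric with positive curvature $\omega_0$, and give $K_X$ the metric induced by $\omega_0$.
Then $\Theta+\Ric=\omega_0$.
So \eqref{eq:curv} holds on $X$, and on every covering, for $\omega=c\,\omega_0$ and $\eps=1/c$ with $c$ large.
Any other metrics on $X$ give equivalent norms.

(2) Let $\sigma$ be the pullback of the canonical section of $\mathcal O(Y)$.
Cover $X$ by finitely many small coordinate polydiscs, each of which misses $Y$ or meets it in $\{z_1=0\}$.
On each sheet over a polydisc, use a fixed trivialization to extend the given section independently of $z_1$, or take $0$ if the polydisc misses $Y$.
Patch these extensions by a partition of unity from $X$.
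This gives a smooth extension $S\in L^p$.

The differences of the local extensions are holomorphic and divisible by $\sigma$.
By Cauchy's estimates, $\db S=\sigma f$ with $f$ smooth, $\db$-closed and in $L^p$.
Solve $\db u=f$ by part (1), applied to $A\otimes\mathcal O(-Y)$.
Then $u$ is smooth, and $S-\sigma u$ is the required extension.
\end{proof}

\subsection{Division and interpolation}
If $\Theta\leq\omega$ and $s$ is a holomorphic section of $L^{\oplus N}$, then $\Delta|s|^2\geq-n|s|^2$.
By (G4) and (G1),
\begin{equation}\label{eq:mean}
\sup_{B(a,2)}|s|^2\leq Cv_a^{-1}\int_{B(a,4)}|s|^2dV,\qquad\|s\|_p^2\leq C\,\|\E|s|^2\|_{p/2}\quad(p\geq2).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:division}]
Let $\varphi$ be plurisubharmonic on $\Omega$.
Skoda's theorem \cite{Sk72} gives a holomorphic solution of $\sum g_ju_j=f$ with
\[
\int_\Omega|u|^2|g|^{-2\alpha k}e^{-\varphi}d\lambda\leq\frac\alpha{\alpha-1}\int_\Omega|f|^2|g|^{-2\alpha k-2}e^{-\varphi}d\lambda,
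\]
whenever the right side is finite.
We may take $\varphi=(m-1)\log\kappa+\psi$ for any $(m-1)\omega$-psh function $\psi$, because $\ddb\log\kappa=\omega$.

Let $\mathcal S$ be the set of all holomorphic solutions, regarded as sections of $(mK_\Omega)^{\oplus N}$.
Since $|g|\leq1$, Theorem \ref{thm:extrapolation} applies to the metric $m\omega$, with
\[
\delta=1-\frac1m,\qquad F=\frac\alpha{\alpha-1}\,|f|^2|g|^{-2\alpha k-2}\kappa^{-m}.
\]
Its conclusion and \eqref{eq:mean} give the estimate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:interp}]
Let $s=s_2+s_\infty$ be holomorphic and put $\ell=\|s_\infty\|_\infty$.
Call $a\in\mathcal N$ good if $\int_{B(a,4)}|s_2|^2dV\leq\ell^2v_a$.
If $a$ is good, then $|s|\leq C\ell$ on $B(a,2)$, by \eqref{eq:mean}.
If $a$ is not good, then $\int_{B(a,4)}|s|^2dV\leq C\int_{B(a,4)}|s_2|^2dV$.

Let $\chi$ be the sum of the $\zeta_a$ over all good $a$, and let $f=s\,\db\chi$.
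Then $\chi s$ and $f$ are bounded by $C\ell$.
Moreover $(1-\chi)s$ and $f$ are supported in the union of the balls $B(a,2)$ with $a$ not good, so their $L^2$ norms are at most $C\|s_2\|_2$.
Let $u$ be the solution of $\db u=f$ given by Theorem \ref{thm:main}.
We take $s_\infty'=\chi s-u$ and $s_2'=(1-\chi)s+u$.

Thus the $K$-functionals of $(A^2,A^\infty)$ and $(L^2,L^\infty)$ are equivalent on holomorphic sections.
The last assertion follows from $(L^2,L^\infty)_{1-2/p,\,p}=L^p$.
\end{proof}

\section{Sharpness of the main theorem}

This section contains the three examples which prove Theorem \ref{thm:sharp}.

\subsection{The upper curvature bound}
The first example is a variant of those in \cite{FS91}.
On $\mc$, with $\omega=i\,dz\wedge d\bar z$, consider the weights
\[
\varphi_N=|z|^2+\frac1N\log\big(|z^N-1|^2+e^{-N^2}\big).
\]
They satisfy $\ddb\varphi_N\geq\omega$.
They are uniformly bounded below on $\{|z|\leq\frac12\}$ and uniformly bounded above on $\{|z|\leq2\}$.
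At the $N$-th roots of unity, $\varphi_N=1-N$.

Let $\chi$ be smooth, equal to $0$ near the origin and to $1$ for $|z|\geq\frac12$, and let $f=\db(\chi/z)$.
Then $|f|^2e^{-\varphi_N}$ is uniformly bounded.
Suppose that $\db u_N=f$ with $|u_N|^2e^{-\varphi_N}$ uniformly bounded.
The entire functions $\chi/z-u_N$ are then uniformly bounded on $\{|z|\leq2\}$.
A subsequence converges to a holomorphic function on $\{|z|<2\}$ which equals $1/z$ on the unit circle.
This is impossible, and (1) follows.

\subsection{Exponents less than two}
On the unit ball $\mathbb B^n$, put $\rho=1-|z|^2$.
Let $L_\nu$ be the trivial bundle with metric $\rho^\nu$, and let $\omega=\Theta=-\nu\,\ddb\log\rho$.
Then $\Ric=-\frac{n+1}\nu\omega$, so \eqref{eq:curv} holds whenever $\nu>n+1$.
The volume form is a constant multiple of $\rho^{-n-1}d\lambda$.

If $n>p/(2-p)$ we may take $\nu=2n/p$.
Then $\|u\|_p^p$ is a constant multiple of $\int|u|^p\rho^{-1}d\lambda$, and no nonzero holomorphic function has finite norm.
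For $\eta>0$ the function $u=\rho^\eta$ has finite norm, and $f=\db u$ satisfies $|f|\leq\eta|u|$.
As $u$ is the only solution of $\db u=f$ in $L^p$ and $\eta$ is arbitrary, no $L^p$ estimate holds.
By the open mapping theorem, some $\db$-closed form in $L^p$ has no solution in $L^p$.
This proves (2).

\subsection{Linear solution operators}
Let $n\geq2$ and $\nu=n+2$.
The group $SU(n,1)$ acts isometrically on $L_\nu$.
Let $\Gamma\subset SU(n,1)$ be a torsion-free cocompact lattice \cite{Bo63} and let $X=\Gamma\backslash\mathbb B^n$.
Then $L_\nu$ descends to $L=K_X\otimes A$ with $A$ ample.
Since $\Gamma$ is residually finite, there are finite coverings $X_j\to X$ whose injectivity radii $R_j$ tend to infinity.
Below, the constants $c,C>0$ do not depend on $j$.

Put $H_j=H^0(X_j,L)$.
By Hirzebruch's proportionality principle, $\chi(X,L)=(n+1)^{1-n}K_X^n>0$.
The Kodaira vanishing theorem then gives
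\begin{equation}\label{eq:dim}
\dim H_j=\chi(X_j,L)=c\vol X_j.
\end{equation}

Let $\eta\geq0$ be smooth on $[0,\infty)$, constant near $0$ and supported in $[0,1]$.
On sections of $L_\nu$ define
\[
Ss(z)=\int_{\mathbb B^n}\eta(d(z,w))\,(1-\langle z,w\rangle)^{-\nu}s(w)\,\rho(w)^\nu\,dV(w).
\]
This operator commutes with $SU(n,1)$.
Normalize $\eta$ so that $S1(0)=1$.
For holomorphic $s$, the mean value property gives $Ss=s$ at the origin, and hence everywhere.
The operator $S$ descends to $X_j$, where $S$ and $\db S$ are bounded on $L^\infty$, uniformly in $j$.

Let $T_j$ be a bounded linear right inverse of $\db$ as in (3), and put $b_j=1+\|T_j\|$.
Then
\[
\Pi_j=(S-T_j\db S)\,S
\]
is a projection of $L^\infty$ onto $H_j$, of norm at most $Cb_j$.
Because of the last factor $S$, it has a continuous kernel $k(z,w)$, holomorphic in $z$.
We have
\[
\sup_z\int_{X_j}|k(z,w)|\,dV(w)\leq Cb_j,\qquad\int_{X_j}k(w,w)\,dV(w)=\tr\Pi_j=\dim H_j.
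\]
By Fubini's theorem and \eqref{eq:dim}, there is a point $w$ such that $k(w,w)\neq0$ and
\[
\int_{X_j}|k(z,w)|\,dV(z)\leq Cb_j\,|k(w,w)|.
\]

Lift $k(\cdot,w)$ to the ball, move a preimage of $w$ to the origin, and normalize.
We obtain a holomorphic function $s$ with $s(0)=1$ and $\int_{B(0,R_j)}|s|\rho^{\nu/2}dV\leq Cb_j$, where $B(0,R_j)$ is the geodesic ball.
The sub-mean value inequality on spheres now gives
\[
\int_{B(0,R_j)}\rho^{-n/2}\,d\lambda\leq Cb_j.
\]
Since $n\geq2$, the left side tends to infinity.
So $\|T_j\|\to\infty$, and the proof of Theorem \ref{thm:sharp} is complete.\qed

\end{document}
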